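\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{Example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hO}{\widehat\Omega}
\newcommand{\hY}{\widehat Y}
\newcommand{\he}{\widehat\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
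\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[On absolute continuity of Brown measures]{On absolute continuity of Brown measures of polynomials in free random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $s_1,\dots,s_d$ be free semicircular elements, and let $p$ be a non-constant noncommutative polynomial with complex coefficients. Write $p=f(q)$, where $f$ is univariate, $q(0)=0$, and $q$ cannot be decomposed further. We prove that the Brown measure of $p(s_1,\dots,s_d)$ is absolutely continuous unless some rotation $\omega q$ has a real characteristic polynomial at every tuple of Hermitian matrices. In the exceptional case, the singular part is carried by the curve $f(\bar\omega\,\R)$ and has a density with respect to length. The exception cannot be removed. We also show that every non-constant polynomial in free circular elements has an absolutely continuous Brown measure, whose density is locally bounded outside a finite set.
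\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. The \emph{Brown measure} \cite{Brown} of $T\in\mathcal M$ is the probability measure
$$
\mu_T=\frac1{2\pi}\,\Delta_z\,\tau\big(\log|T-z|\big)
$$
on $\C$, where the Laplacian is taken in the sense of distributions. For a matrix it is the empirical distribution of the eigenvalues, and for a normal operator it is the spectral distribution. When $T$ is a polynomial in free semicircular or circular elements, $\mu_T$ is the natural limit law for the eigenvalues of the same polynomial in independent Wigner or Ginibre matrices; see \cite{BSS,CGH}.

The regularity of $\mu_T$ is well understood when the polynomial is self-adjoint. Shlyakhtenko and Skoufranis \cite{SS} proved that a non-constant self-adjoint polynomial in free semicircular elements has no atoms and has an algebraic Cauchy transform. Its distribution therefore has a piecewise analytic density on the real line. Results for more general variables were obtained in \cite{MSW,CS,BM}.

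For non-normal polynomials, regularity has been established in families with additional structure. These include $R$--diagonal elements \cite{HL}, sums of a circular or elliptic element and an operator free from it \cite{BL,BYZ}, and matrix-valued circular elements whose covariance is bounded below \cite{AK}. For a general polynomial, Belinschi, \'Sniady and Speicher \cite{BSS} gave a procedure which computes $\mu_T$ as a weak limit of smooth measures, but it does not tell whether the limit has a density. As far as we know, this question has been open even for polynomials in circular elements.

\medskip

The usual route to $\mu_T$ is to replace $T-z$ with a linear matrix pencil, to embed the pencil into a Hermitian one, and to study the matrix-valued resolvent $G(z,\eps)$ of the latter at the point $i\eps$. There are then two tasks:
\begin{itemize}
\item[(I)] to bound $G(z,\eps)$ uniformly as $\eps\to0$;
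\item[(II)] to bound the derivative in $z$ of its off-diagonal blocks, again uniformly in $\eps$.
\end{itemize}
Task (I) concerns small singular values, and it cannot decide absolute continuity. Indeed, for a semicircular element $s$ and a circular element $c$, the operators $|s|$ and $|c|$ have the same distribution, while $\mu_s$ lives on a segment and $\mu_c$ is uniform on a disc. The stability theory of the Dyson equation \cite{AEK,AK} treats such problems under a lower bound on the covariance operator. The pencils which come from polynomials are sparse and generally violate that bound.

\medskip

Here we carry out both tasks for an arbitrary polynomial. Let $\C\langle x\rangle=\C\langle x_1,\dots,x_d\rangle$ be the free algebra. Call $q\in\C\langle x\rangle$ \emph{composite} if it is a univariate polynomial of degree at least two in another element of $\C\langle x\rangle$. By induction on the degree, every non-constant $p$ can be written as
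\begin{equation}\label{eq:dec}
p=f(q),\qquad f\in\C[t],\quad q\text{ non-composite},\quad q(0)=0.
\end{equation}
Call $q$ \emph{pseudo-Hermitian} if the characteristic polynomial of $q(X)$ has real coefficients for every tuple $X=(X_1,\dots,X_d)$ of Hermitian matrices of every size.

\begin{theorem}\label{thm:main}
Let $s=(s_1,\dots,s_d)$ be free standard semicircular elements. Let $p\in\C\langle x\rangle$ be non-constant, let $f,q$ be as in \eqref{eq:dec}, and put $\mu:=\mu_{p(s)}$. There is a finite set $\cE\subset\C$ for which the following holds.
\begin{itemize}
\item[(a)] Suppose that $\omega q$ is not pseudo-Hermitian for any $|\omega|=1$. Then $\mu$ is absolutely continuous with respect to area, and its density is locally bounded on $\C\setminus\cE$.
\item[(b)] Suppose that $\omega q$ is pseudo-Hermitian for some $|\omega|=1$, and let $\Gamma:=f(\bar\omega\,\R)$. Then $\mu|_\Gamma$ is absolutely continuous with respect to length. The measure $\mu|_{\C\setminus\Gamma}$ is absolutely continuous with respect to area, and its density is locally bounded on $\C\setminus(\Gamma\cup\cE)$.
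\end{itemize}
In both cases the planar density has a semialgebraic version. In particular, it is real analytic outside a real algebraic curve.
\end{theorem}

Thus a singular component can only come from a reflection symmetry of the spectrum which is present for all Hermitian matrices. That such a symmetry can put a positive fraction of the eigenvalues on the real axis is familiar in physics; see \cite{FR}. Circular elements never have this symmetry, and for them we can allow matrix coefficients.

\begin{theorem}\label{thm:circ}
Let $c=(c_1,\dots,c_d)$ be $*$--free circular elements, and let $P$ be a $k\times k$ matrix over $\C\langle x\rangle$. Then $\mu_{P(c)}$ is the sum of finitely many atoms and an absolutely continuous measure. The density of the latter is semialgebraic and locally bounded outside a finite set. If $k=1$ and $P$ is non-constant, then $\mu_{P(c)}$ is absolutely continuous.
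\end{theorem}

The condition in Theorem~\ref{thm:main}(a) is often easy to check.

\begin{cor}[Two sufficient conditions]\label{cor:suff}
The measure $\mu_{p(s)}$ is absolutely continuous in each of the following cases:
\begin{itemize}
\item[(i)] the set $p(\R^d)$ of values at real scalar points has positive area;
\item[(ii)] $p$ is a polynomial in $y:=(x_1+ix_2)/\sqrt2$ and $x_3,\dots,x_d$, and $y$ occurs in it.
\end{itemize}
\end{cor}

The exceptions in these statements are needed. The operator $(1+s_1^2)s_2$ is similar to a self-adjoint one, so its Brown measure lives on $\R$. The density of $\mu_{c_1c_2}$ is $1/(2\pi|z|)$ on the unit disc \cite{HL}, so $\cE$ may be non-empty. The result also depends on the law of the variables, since the Brown measure of a Haar unitary is uniform on a circle. We do not compute the mass of $\Gamma$ in case (b). It can vanish: $x_1x_2$ is pseudo-Hermitian, but $s_1s_2$ is $R$--diagonal and its Brown measure is rotation invariant. The absence of atoms can also be derived from \cite{SS}; the new content is the exclusion of other singular components and the bound on the density.

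\bigskip

We close the introduction with an outline of the argument. For all but finitely many $z$, the pencil attached to $p-z$ can be put into block triangular form, holomorphically in $z$, with diagonal blocks which cannot be split further. The logarithmic determinant is additive over the blocks, so it is enough to treat one irreducible block.

For task (I), we rescale the coefficients of the block by the imaginary parts of $G$ and $G^{-1}$. The Dyson equation shows that the rescaled coefficients are bounded. A large gap in the spectrum of one of the rescaling matrices would then force a zero corner in all the coefficients, which irreducibility forbids (Subsections~\ref{ss:scaling} and~\ref{ss:apriori}).

For task (II), we prove an exact identity which shows that the derivative of $G$ almost intertwines the Hermitized pencil with itself (Subsection~\ref{ss:energy}). By Schur's lemma, an intertwiner has no off-diagonal blocks unless the pencil is equivalent to its adjoint. In Section~\ref{s:appl} we use factorization in the free algebra to show that such an equivalence, for infinitely many $z$, makes a rotation of $q$ pseudo-Hermitian.

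\section{Notation and preliminaries}

\subsection{Notation and definitions}

\begin{notation}[Norms and traces]
We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm, and $\Tr$ for the unnormalized trace. For a square matrix $M$, $\im M:=(M-M^*)/(2i)$.
\end{notation}

\begin{notation}[Tuples and pencils]
A tuple of size $m$ is a sequence $\bA=(A_0,\dots,A_d)$ of $m\times m$ matrices. Its pencil is
$$
L_\bA(x):=A_0\otimes 1+\sum_{j=1}^dA_j\otimes x_j .
$$
We put $\bA^*:=(A_0^*,\dots,A_d^*)$ and $g\bA h:=(gA_0h,\dots,gA_dh)$. If $g,h$ are invertible, then $\bA$ and $g\bA h$ are called equivalent. For a subspace $U$, we put $\bA U:=A_0U+\dots+A_dU$.
\end{notation}

\begin{defi}[Irreducible, self-dual and trivial tuples]
A tuple $\bA$ of size $m$ is {\bf irreducible} if $\bA\ne0$ and $\dim\bA U>\dim U$ whenever $0<\dim U<m$. It is {\bf self-dual} if it is equivalent to $\bA^*$. It is {\bf trivial} if $m=1$ and $A_1=\dots=A_d=0$.
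\end{defi}

Equivalently, $\bA$ is irreducible if no equivalent tuple has a common zero block of size $r\times t$ with $r,t\ge1$ and $r+t\ge m$. Hence $\bA^*$ is irreducible together with $\bA$. An irreducible tuple satisfies $\dim\bA U\ge\dim U$ for all subspaces $U$.

The definition makes sense over any field. Since Grassmannians are projective, the reducible tuples of size $m$ are the common zeros of a family of polynomials with rational coefficients. The family is the same for all algebraically closed fields of characteristic zero. In particular, the irreducible complex tuples form an open set.

\begin{notation}[Logarithmic determinants]
For $T\in M_m(\mathcal M)$, let
$$
\ell(T):=\lim_{\eps\downarrow0}\,(\Tr\otimes\tau)\log(T^*T+\eps^2)\in[-\infty,\infty).
$$
For a tuple $\bA$, let $\Phi(\bA):=\ell(L_\bA(s))$.
\end{notation}

\subsection{Determinants and the Dyson equation}

Brown measures of elements of $M_k(\mathcal M)$ are taken with respect to the normalized trace.

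\begin{theorem}[{\cite{Brown}; see also \cite[Section~2]{HS}}]\label{thm:FK}
We have $\ell(TT')=\ell(T)+\ell(T')$, and $\ell(g\otimes1)=2\log|\det g|$ for $g\in M_m(\C)$. If $T$ is block triangular with square diagonal blocks, then $\ell(T)$ is the sum of the values of $\ell$ on these blocks. For $T\in M_k(\mathcal M)$ and every $z\in\C$,
$$
\ell(T-z)=2k\int\log|w-z|\,d\mu_T(w).
$$
Finally, $\mu_{f(T)}=f_*\mu_T$ for every $f\in\C[t]$.
\end{theorem}

\begin{theorem}[{\cite{HT,HRS}}]\label{thm:dyson}
Let $\cA_0,\dots,\cA_d$ be Hermitian matrices of the same size, let $\eps>0$, and put $\cS(M):=\sum_{j=1}^d\cA_jM\cA_j$. Then
$$
G:=({\rm id}\otimes\tau)\Big(\cA_0\otimes1+\sum_{j=1}^d\cA_j\otimes s_j-i\eps\Big)^{-1}
$$
is the unique matrix with $\im G>0$ which satisfies
\begin{equation}\label{eq:dyson}
G^{-1}=\cA_0-i\eps-\cS(G).
\end{equation}
\end{theorem}

\subsection{Factorization in the free algebra}

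An element of $\C\langle x\rangle$ is \emph{irreducible} if it is non-constant and is not a product of two non-constant elements.

\begin{theorem}\label{thm:alg}
Let $q\in\C\langle x\rangle$.
\begin{itemize}
\item[(i)] {\rm(Amitsur; see \cite[Section~3.2]{Rowen}.)} If $q\ne0$, then for all large $n$ the polynomial $\det q(X)$ on $M_n(\C)^d$ is not identically zero.
\item[(ii)] {\rm(Vol\v ci\v c \cite{Volcic}.)} If $q$ is non-constant and non-composite, then $q-z$ is irreducible for all but finitely many $z\in\C$.
\item[(iii)] {\rm(Helton, Klep and Vol\v ci\v c \cite{HKV}.)} If $q$ is irreducible and $q(0)\ne0$, then for all large $n$ the polynomial $\det q(X)$ on $M_n(\C)^d$ is irreducible.
\end{itemize}
\end{theorem}

Hermitian tuples are Zariski dense in $M_n(\C)^d$, so in (i) the determinant is non-zero at some Hermitian tuple.

\subsection{A scaling estimate for irreducible tuples}\label{ss:scaling}

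Irreducible tuples are the stable representations of the Kronecker quiver in the sense of King \cite{King}. The three lemmas below are elementary forms of known facts about such representations. The last one is close to the estimates used in operator scaling \cite{Gurvits}.

A \emph{triangular form} of $\bA$ is an equivalent tuple whose matrices are block upper triangular with respect to one partition, with square diagonal blocks.

\begin{lemma}\label{lem:tri}
Over any field, every tuple has a triangular form in which each diagonal block is either irreducible or the zero tuple of size one.
\end{lemma}
\begin{proof}
Take a triangular form with the largest number of diagonal blocks. Suppose that a block $\bB$ of size at least two is reducible. Then there are non-zero proper subspaces $U,U'$ of equal dimension with $\bB U\subset U'$. Bases adapted to $U$ and $U'$ split this block, which is a contradiction.
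\end{proof}

\begin{lemma}[Schur's lemma]\label{lem:schur}
Let $\bA,\bB$ be irreducible complex tuples of size $m$, and let $A_jR=QB_j$ for $0\le j\le d$. Then either $R=Q=0$, or both $R$ and $Q$ are invertible. If $\bA=\bB$, then $R=Q=aI$ for some $a\in\C$.
\end{lemma}
\begin{proof}
The inclusion $\bB(\ker R)\subset\ker Q$ gives ${\rm rank}\,Q\le{\rm rank}\,R$. The inclusion $\bA({\rm ran}\,R)\subset{\rm ran}\,Q$ gives the opposite inequality, which is strict if $0<{\rm rank}\,R<m$. So both ranks equal $0$ or both equal $m$. If $\bA=\bB$, apply this to $R-aI$ and $Q-aI$, where $a$ is an eigenvalue of $R$.
\end{proof}

Consequently, an irreducible $\bA$ fails to be self-dual exactly when the linear map $(R,Q)\mapsto(A_jR-QA_j^*)_{j=0}^d$ is injective. This is an open condition.

\begin{lemma}\label{lem:scaling}
Let $\cK$ be a compact set of irreducible tuples of size $m$, and let $M\ge1$. There is $C=C(\cK,M)$ with the following property. Let $\bA\in\cK$, and let $g,h$ be invertible matrices with $\max_j\|gA_jh\|\le M$. Then $|\det(gh)|\le C$. If in addition $|\det(gh)|\ge1/M$, then the product of any singular value of $g$ and any singular value of $h$ lies in $[1/C,C]$.
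\end{lemma}
\begin{proof}
Write $g=u_1\diag(\sigma_r)u_2$ and $h=v_1\diag(\sigma'_t)v_2$, with unitary $u_1,u_2,v_1,v_2$ and non-increasing singular values. Let $B_j:=u_2A_jv_1$. Then
$$
\sigma_a\,|(B_j)_{a,b}|\,\sigma_b'\le M\quad\text{for all }a,b,j.
$$
By irreducibility and compactness of $\cK\times U(m)^2$, there is $c=c(\cK)>0$ such that whenever $r+t\ge m$, the upper left $r\times t$ corner of some $B_j$ contains an entry of modulus at least $c$. Therefore
\begin{equation}\label{eq:corner}
\sigma_r\sigma_t'\le C_0:=M/c\qquad\text{for }1\le r,t\le m,\ r+t\ge m.
\end{equation}
It follows that $|\det(gh)|=\prod_{r}\sigma_r\sigma'_{m+1-r}\le C_0^m$.

If this product is at least $1/M$, then each of its $m$ factors is at least $c_0:=M^{-1}C_0^{1-m}$. Using \eqref{eq:corner} with $r+t=m$, we get
$$
\frac{\sigma_r}{\sigma_{r+1}}=\frac{\sigma_r\sigma'_{m-r}}{\sigma_{r+1}\sigma'_{m-r}}\le\frac{C_0}{c_0},\qquad 1\le r<m.
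$$
The same bound holds for $\sigma'_t/\sigma'_{t+1}$. Since $c_0\le\sigma_1\sigma_m'\le C_0$, the lemma follows.
\end{proof}

\section{The logarithmic determinant of a semicircular pencil}\label{s:pencil}

Fix $m$ and $d$, and regard the complex tuples of size $m$ as a real Euclidean space. Let $\mathcal I$ be the open set of irreducible tuples. Let $\mathcal U\subset\mathcal I$ be the open subset of those which are not self-dual. All the analysis in the paper is contained in the next theorem.

\begin{theorem}\label{thm:pencil}
The function $\Phi$ is finite and locally Lipschitz on $\mathcal I$. It is differentiable on $\mathcal U$, and its gradient there is locally Lipschitz and semialgebraic.
\end{theorem}

\begin{Remark}
For Hermitian tuples with $A_0=0$, Mai and Speicher \cite{MS} expressed $\Phi$ through Gurvits' capacity. We need no explicit formula of that kind.
\end{Remark}

\begin{Example}
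Let $m=d=1$ and $\bA=(-z,1)$. This tuple is irreducible, and it is self-dual exactly when $z$ is real. Here $\Phi$ is twice the logarithmic potential of the semicircle law. It is Lipschitz, and it is not differentiable at the points of $(-2,2)$. So $\mathcal U$ cannot be replaced with $\mathcal I$ in the second assertion.
\end{Example}

\subsection{Hermitization}

Given $\bA$ and $\eps>0$, write $L:=L_\bA(s)$ and set
$$
\cA_j:=\begin{pmatrix}0&A_j\\A_j^*&0\end{pmatrix},\qquad
\Phi_\eps(\bA):=(\Tr\otimes\tau)\log(L^*L+\eps^2).
$$
Let $\cS$ and $G$ be as in Theorem~\ref{thm:dyson}. Both $G$ and $\Phi_\eps$ depend smoothly on $(\bA,\eps)$. We view $2m\times2m$ matrices as $2\times2$ block matrices.

By the definition of $G$, we have $G=H+i\Omega$. Here $H$ is Hermitian with zero diagonal blocks, and $\Omega=\diag(V_1,V_2)$ with
$$
V_1=\eps\,({\rm id}\otimes\tau)(LL^*+\eps^2)^{-1},\qquad
V_2=\eps\,({\rm id}\otimes\tau)(L^*L+\eps^2)^{-1}.
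$$
Since $LL^*$ and $L^*L$ have the same distribution,
\begin{equation}\label{eq:alpha}
0<\Omega\le\eps^{-1}I,\qquad \alpha:=\Tr V_1=\Tr V_2 .
\end{equation}
Put $Y:=-\im(G^{-1})=G^{-1}\Omega\,(G^*)^{-1}$. Taking imaginary parts in \eqref{eq:dyson} gives
\begin{equation}\label{eq:ward}
Y=\eps I+\cS(\Omega),\qquad \Omega=GYG^* .
\end{equation}
In particular, $Y=\diag(Y_1,Y_2)$ is block diagonal.

A dot will denote the derivative, at fixed $\eps$, along a line $\bA+t\dot\bA$, $t\in\R$. Thus
$$
\dot\cS(M)=\sum_{j=1}^d\big(\dot\cA_jM\cA_j+\cA_jM\dot\cA_j\big).
$$
The maps $\cS$ and $\dot\cS$ are symmetric for the pairing $\Tr(MM')$. They preserve Hermitian matrices, block diagonal matrices, and matrices with zero diagonal blocks. Differentiating \eqref{eq:dyson}, we get
\begin{equation}\label{eq:lin}
G^{-1}\dot GG^{-1}=\cS(\dot G)-\cB,\qquad \cB:=\dot\cA_0-\dot\cS(G).
\end{equation}
The following formulas are standard.

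\begin{lemma}\label{lem:free}
We have
\begin{align}
\Phi_\eps&=-\log|\det G|+\tfrac12\re\Tr\big(G\,\cS(G)\big),\label{eq:free}\\
\dot\Phi_\eps&=\Tr(H\dot\cA_0)-\tfrac12\Tr\big(H\dot\cS(H)\big)+\tfrac12\Tr\big(\Omega\,\dot\cS(\Omega)\big).\label{eq:grad}
\end{align}
\end{lemma}
\begin{proof}
Let a prime denote the derivative in $\eps$. By \eqref{eq:dyson}, $G^{-1}G'G^{-1}=iI+\cS(G')$. Hence the derivative of the right side of \eqref{eq:free} is
$$
-\re\Tr\big(iG+G\cS(G')\big)+\re\Tr\big(G'\cS(G)\big)=\Tr\Omega=\Phi_\eps'.
$$
Both sides of \eqref{eq:free} equal $2m\log\eps+o(1)$ as $\eps\to\infty$, so they coincide. The same computation with \eqref{eq:lin} gives
$$
\dot\Phi_\eps=\re\Tr(G\dot\cA_0)-\tfrac12\re\Tr\big(G\dot\cS(G)\big).
$$
Substituting $G=H+i\Omega$ yields \eqref{eq:grad}.
\end{proof}

\subsection{A priori bounds}\label{ss:apriori}

In the rest of the section, $\cK$ is a compact set of tuples, $\bA\in\cK$ and $0<\eps\le1$. The letter $C$ and the symbol $O(\cdot)$ refer to constants which depend only on $\cK$, $m$ and $d$.

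The normalization in the next proof is a variant of the one used by Ajanki, Erd\H os and Kr\"uger \cite{AEK}. For the vector equation, boundedness under an indecomposability assumption goes back to \cite{QVE}.

\begin{prop}\label{prop:apriori}
If $\cK\subset\mathcal I$, then
$$
\|G\|+\|G^{-1}\|+|\Phi_\eps|+\alpha\le C,\qquad
C^{-1}\alpha I\le\Omega\le C\alpha I,\qquad
C^{-1}\alpha I\le Y\le C\alpha I .
$$
\end{prop}
\begin{proof}
By \eqref{eq:ward}, the matrix $u:=\Omega^{-1/2}GY^{1/2}$ is unitary. Put
$$
\widetilde\cA_j:=Y^{-1/2}\cA_j\Omega^{1/2},\qquad 0\le j\le d.
$$
Then $\sum_{j\ge1}\widetilde\cA_j\widetilde\cA_j^{\,*}=Y^{-1/2}\cS(\Omega)Y^{-1/2}\le I$, so $\|\widetilde\cA_j\|\le1$ for $j\ge1$. Equation \eqref{eq:dyson} becomes
$$
\widetilde\cA_0=u^{-1}+i\eps\,Y^{-1/2}\Omega^{1/2}+\sum_{j\ge1}\widetilde\cA_j\,u\,\widetilde\cA_j .
$$
Since $Y\ge\eps I$ and $\Omega\le\eps^{-1}I$, we get $\|\widetilde\cA_0\|\le d+2$. Also,
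$$
\big|\Tr(G\cS(G))\big|=\Big|\sum_{j\ge1}\Tr\big((u\widetilde\cA_j)^2\big)\Big|\le2md .
$$
Clearly $\Phi_\eps\le\Phi_1\le C$. Therefore \eqref{eq:free} implies
\begin{equation}\label{eq:detlow}
\det\big(Y_1^{-1/2}V_2^{1/2}\big)\,\det\big(Y_2^{-1/2}V_1^{1/2}\big)=|\det G|\ge1/C .
\end{equation}

The non-zero blocks of $\widetilde\cA_j$ are $Y_1^{-1/2}A_jV_2^{1/2}$ and $Y_2^{-1/2}A_j^*V_1^{1/2}$. Apply Lemma~\ref{lem:scaling} to $\bA$ and to $\bA^*$. Its first assertion bounds both factors in \eqref{eq:detlow} from above, so both are also bounded from below. Its second assertion shows that every eigenvalue of $V_2$ is comparable to every eigenvalue of $Y_1$, and likewise for $V_1$ and $Y_2$. By \eqref{eq:alpha}, all these eigenvalues are comparable to $\alpha$.

The identity $G=\Omega^{1/2}uY^{-1/2}$ now bounds $G$ and $G^{-1}$. The bounds on $\alpha$ and $|\Phi_\eps|$ follow from this and \eqref{eq:free}.
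\end{proof}

\subsection{An energy identity}\label{ss:energy}

The number $\alpha$ may tend to zero with $\eps$, so we divide by it. Let $\hO:=\Omega/\alpha$, $\hY:=Y/\alpha$ and $\he:=\eps/\alpha$. By \eqref{eq:ward},
\begin{equation}\label{eq:ward2}
\cS(\hO)=\hY-\he I,\qquad \hO=G\hY G^*.
\end{equation}
Define
\begin{equation}\label{eq:RQ}
Q:=\hO^{-1}\dot G,\qquad R:=G^*QG^{-1},\qquad E_j:=\cA_jR-Q\cA_j\quad(0\le j\le d),
\end{equation}
and
$$
\cD:=\sum_{j=1}^d\big\|\hO^{1/2}E_j\hO^{1/2}\big\|_{HS}^2
+\he\,\big\|R\,\hO^{1/2}\big\|_{HS}^2+\he\,\big\|\hO^{1/2}Q\big\|_{HS}^2 .
$$

\begin{lemma}\label{lem:energy}
For every tuple $\bA$ and every direction $\dot\bA$,
\begin{align}
\cD&=-2\re\Tr\big(\hO R^*\cB\big),\label{eq:energy}\\
E_0&=-i\eps(R+Q)+\sum_{j=1}^d\big(\cA_jG^*E_j+E_jG\cA_j\big).\label{eq:E0}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq:ward2}, $\hY R=G^{-1}\hO QG^{-1}=G^{-1}\dot GG^{-1}$. So \eqref{eq:lin} reads
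$$
\cS(\hO Q)=\hY R+\cB .
$$
Let $N:=\Tr(\hO R^*\hY R)$, which is real. Substituting $R=G^*QG^{-1}$ and using \eqref{eq:ward2} twice, we find
$$
N=\Tr\big(Q^*\hO Q\,G^{-1}\hO(G^*)^{-1}\big)=\Tr(Q^*\hO Q\hY).
$$
Put $F_j:=\hO^{1/2}\cA_jR\,\hO^{1/2}$ and $F_j':=\hO^{1/2}Q\cA_j\hO^{1/2}$. Summing over $1\le j\le d$,
\begin{align*}
\sum_j\|F_j\|_{HS}^2&=\Tr\big(\hO R^*\cS(\hO)R\big)=N-\he\,\|R\,\hO^{1/2}\|_{HS}^2,\\
\sum_j\|F_j'\|_{HS}^2&=\Tr\big(Q^*\hO Q\,\cS(\hO)\big)=N-\he\,\|\hO^{1/2}Q\|_{HS}^2,\\
\sum_j\Tr(F_j^*F_j')&=\Tr\big(\hO R^*\cS(\hO Q)\big)=N+\Tr(\hO R^*\cB).
\end{align*}
Expanding $\sum_j\|F_j-F_j'\|_{HS}^2$ gives \eqref{eq:energy}.

Next, \eqref{eq:dyson} and its adjoint give
$$
\cA_0R=(G^*)^{-1}R-i\eps R+\cS(G^*)R,\qquad
Q\cA_0=QG^{-1}+i\eps Q+Q\cS(G).
$$
The first terms on the right sides are equal. Since $G^*Q=RG$, for $j\ge1$ we have
$$
\cA_jG^*\cA_jR=\cA_jG^*E_j+\cA_jRG\cA_j=\cA_jG^*E_j+E_jG\cA_j+Q\cA_jG\cA_j .
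$$
Summing over $j$ and subtracting proves \eqref{eq:E0}.
\end{proof}

\begin{prop}\label{prop:stab}
If $\cK\subset\mathcal U$ and $\max_j\|\dot A_j\|\le1$, then $\|\dot H\|+\alpha\|\dot\Omega\|\le C$.
\end{prop}
\begin{proof}
Set $\delta:=\sqrt{\cD}$. By Proposition~\ref{prop:apriori}, the matrices $\hO^{\pm1}$ and $G^{\pm1}$ are bounded, and $\eps^2\le\eps\le C\he$. The definition of $\cD$ therefore gives
$$
\max_{j\ge1}\|E_j\|+\eps\big(\|R\|+\|Q\|\big)\le C\delta .
$$
By \eqref{eq:E0}, also $\|E_0\|\le C\delta$.

Consider the linear map $\Lambda_\bA:(R,Q)\mapsto(\cA_jR-Q\cA_j)_{j=0}^d$ on pairs of arbitrary $2m\times2m$ matrices. In terms of blocks, its kernel is given by the equations
\begin{align*}
A_jR_{22}&=Q_{11}A_j,& A_j^*R_{11}&=Q_{22}A_j^*,\\
A_jR_{21}&=Q_{12}A_j^*,& A_j^*R_{12}&=Q_{21}A_j,
\end{align*}
for $0\le j\le d$. Since $\bA$ is irreducible and not self-dual, Lemma~\ref{lem:schur} shows that the kernel consists of the pairs $(\diag(bI,aI),\diag(aI,bI))$ with $a,b\in\C$. This space does not depend on $\bA$. By compactness of $\cK$, the maps $\Lambda_\bA$ are uniformly bounded below on its orthogonal complement. Hence, for the matrices \eqref{eq:RQ}, there are $a,b\in\C$ such that
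\begin{equation}\label{eq:near}
R=\diag(bI,aI)+O(\delta),\qquad Q=\diag(aI,bI)+O(\delta).
\end{equation}

Now compare blocks in $\dot H+i\dot\Omega=\hO Q$. The off-diagonal blocks give $\|\dot H\|\le C\delta$. The diagonal blocks give
$$
i\Tr\dot V_1=a+O(\delta),\qquad i\Tr\dot V_2=b+O(\delta).
$$
These traces are equal by \eqref{eq:alpha}, so $|a-b|\le C\delta$. Further, insert \eqref{eq:near} into $RG=G^*Q$. The upper left block gives $i(a+b)V_1=O(\delta)$, that is, $\alpha|a+b|\le C\delta$. As $\alpha\le C$, we conclude that $\alpha(|a|+|b|)\le C\delta$. Thus
\begin{equation}\label{eq:delta}
\|\dot H\|+\alpha\|\dot\Omega\|+\alpha\|R\|\le C\delta .
\end{equation}

It remains to bound $\delta$. The off-diagonal part of $\cB$ is $\dot\cA_0-\dot\cS(H)=O(1)$, and its diagonal part is $-i\dot\cS(\Omega)=O(\alpha)$. Since $\hO$ is block diagonal, in \eqref{eq:energy} the off-diagonal part of $\cB$ is paired only with the off-diagonal part of $R$. The latter is $O(\delta)$ by \eqref{eq:near}. Hence
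$$
\delta^2\le C\delta+C\alpha\|R\|\le C\delta .
$$
So $\delta\le C$, and \eqref{eq:delta} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pencil}}

By Proposition~\ref{prop:apriori} and \eqref{eq:grad}, the functions $\Phi_\eps$ and their gradients are bounded on compact subsets of $\mathcal I$, uniformly in $\eps\le1$. Since $\Phi_\eps\to\Phi$ pointwise, $\Phi$ is finite and locally Lipschitz on $\mathcal I$.

Differentiate \eqref{eq:grad} once more along the same line, with $\max_j\|\dot A_j\|\le1$. This gives
$$
|\ddot\Phi_\eps|\le C\big(1+\|\dot H\|+\alpha\|\dot\Omega\|\big).
$$
By Proposition~\ref{prop:stab}, the Hessians of $\Phi_\eps$ are uniformly bounded on compact subsets of $\mathcal U$. Therefore $\Phi$ is differentiable on $\mathcal U$, its gradient is locally Lipschitz, and $\nabla\Phi_\eps\to\nabla\Phi$ there.

By the uniqueness in Theorem~\ref{thm:dyson}, the graph of $(\bA,\eps)\mapsto G$ is described by polynomial equations and the inequality $\im G>0$. So $G$ is semialgebraic, and by \eqref{eq:grad} so is $(\bA,\eps)\mapsto\nabla\Phi_\eps(\bA)$. By the Tarski--Seidenberg theorem \cite{BCR}, the set $\mathcal U$ and the limit $\nabla\Phi$ are semialgebraic as well. \qed

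\section{Applications to Brown measures}\label{s:appl}

Let $P$ be a $k\times k$ matrix over $\C\langle x\rangle$. We first linearize it by Higman's method \cite{Higman}. For a square matrix $M$, a column $v$ and a row $w$ over $\C\langle x\rangle$,
$$
\begin{pmatrix}I&-v\\0&1\end{pmatrix}
\begin{pmatrix}M+vw&0\\0&1\end{pmatrix}
\begin{pmatrix}I&0\\w&1\end{pmatrix}
=\begin{pmatrix}M&-v\\w&1\end{pmatrix}.
$$
Apply this identity repeatedly to $P-z$, each time splitting one monomial of degree at least two. We arrive at the pencil of a tuple $\bA(z)$ whose entries are affine in $z$. By Theorem~\ref{thm:FK},
\begin{equation}\label{eq:linz}
U(z):=\ell(P(s)-z)=\Phi(\bA(z)),\qquad \det(P(X)-z)=\det L_{\bA(z)}(X),
\end{equation}
where $X$ is any tuple of matrices. Recall that $\mu_{P(s)}=\Delta U/(4\pi k)$.

\begin{lemma}\label{lem:atoms}
If $k=1$ and $P$ is non-constant, then $\mu_{P(s)}$ has no atoms.
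\end{lemma}
\begin{proof}
Fix $z$ and apply Lemma~\ref{lem:tri} to $\bA(z)$. By Theorem~\ref{thm:alg}(i) and \eqref{eq:linz}, no diagonal block is zero. So $U(z)$ is finite by Theorems~\ref{thm:FK} and~\ref{thm:pencil}. An atom at $z$ would give $U(z)=-\infty$.
\end{proof}

\subsection{Triangular forms depending on $z$}

Let $Z$ be the set of all $z\in\C$ such that some triangular form of $\bA(z)$ has a diagonal block which is irreducible, non-trivial and self-dual.

\begin{prop}\label{prop:general}
There is a finite set $\cE_0\subset\C$ with the following properties.
\begin{itemize}
\item[(i)] For $z$ in a compact subset of $\C\setminus\cE_0$ and all small $r$, the disc with center $z$ and radius $r$ has $\mu_{P(s)}$--measure at most $Cr$, where $C$ depends only on $P$ and the compact set.
\item[(ii)] Let $\mathcal F$ be a closed semialgebraic set containing $\cE_0\cup Z$. Then on $\C\setminus\mathcal F$ the measure $\mu_{P(s)}$ has a locally bounded semialgebraic density.
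\end{itemize}
\end{prop}
\begin{proof}
Let $\mathbb K$ be an algebraic closure of the field $\C(z)$. Apply Lemma~\ref{lem:tri} to $\bA(z)$ over $\mathbb K$. We get invertible matrices $g,h$ over $\mathbb K$ such that $g\bA h$ is block triangular, with diagonal blocks $\bB^{(1)},\dots,\bB^{(\nu)}$. No block is zero, because $\det A_0(z)=\det(P(0)-z)\ne0$ in $\mathbb K$. Hence all blocks are irreducible over $\mathbb K$.

The entries of $g$ and $h$ lie in a finite extension of $\C(z)$. They are therefore meromorphic functions on a compact Riemann surface which is a branched cover of the $z$--sphere. For each block, choose a polynomial with rational coefficients which vanishes on all reducible tuples of that size but not at the block. Its value at the block is a non-zero meromorphic function. For each non-trivial block of size one, choose also a non-zero entry $B_j$ with $j\ge1$.

Let $\cE_0$ consist of the branch values and the finite $z$--coordinates of the following points: the poles of the entries of $g$ and $h$, the zeros of $\det(gh)$, and the zeros of the functions just chosen. This set is finite.

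On any simply connected open subset of $\C\setminus\cE_0$, we can choose holomorphic branches of $g$ and $h$. The blocks $\bB^{(l)}(z)$ are then irreducible complex tuples which depend holomorphically on $z$. Each of them is trivial either for all $z$ in the subset or for none. By Theorem~\ref{thm:FK},
\begin{equation}\label{eq:sum}
U(z)=\sum_{l=1}^\nu\Phi\big(\bB^{(l)}(z)\big)-2\log\big|\det\big(g(z)h(z)\big)\big| .
\end{equation}

By Theorem~\ref{thm:pencil}, $U$ is locally Lipschitz on $\C\setminus\cE_0$. Let $\varphi\ge0$ be smooth, equal to $1$ on a disc of radius $r$, supported in the concentric disc of radius $2r$, and such that $|\nabla\varphi|\le2/r$. Then $\int\varphi\,\Delta U=-\int\nabla\varphi\cdot\nabla U\le Cr$. This proves (i).

For (ii), note that a trivial block contributes the harmonic function $2\log|B_0^{(l)}(z)|$ to \eqref{eq:sum}. Outside $\mathcal F$, every other block is irreducible and not self-dual. By Theorem~\ref{thm:pencil}, $\nabla U$ is locally Lipschitz on $\C\setminus\mathcal F$. Hence $\Delta U$ is a locally bounded function there, and it agrees almost everywhere with the pointwise Laplacian.

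Up to a null set, $\C\setminus\mathcal F$ is a finite union of simply connected open semialgebraic cells. On each cell the branches of $g$ and $h$ are semialgebraic. By \eqref{eq:sum}, Theorem~\ref{thm:pencil} and the chain rule, so is $\nabla U$. A semialgebraic function on the plane is real analytic outside an algebraic curve, and its derivatives there are semialgebraic \cite{BCR}. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circ}]
Write $c_j=(s_{2j-1}+is_{2j})/\sqrt2$ with $2d$ free semicircular elements. Linearize $P-z$ in the original $d$ variables, and then make this substitution. The resulting tuple satisfies $A_{2j}=iA_{2j-1}$ for $1\le j\le d$. The same relation holds for every diagonal block $\bB$ of every triangular form.

Suppose that $g\bB h=\bB^*$. Then
$$
iB_{2j-1}^*=gB_{2j}h=B_{2j}^*=-iB_{2j-1}^*,
$$
so $B_1=\dots=B_{2d}=0$. An irreducible tuple with this property has size one, and so it is trivial. Thus $Z$ is empty. Apply Proposition~\ref{prop:general}(ii) with $\mathcal F=\cE_0$. The last assertion follows from Lemma~\ref{lem:atoms}.
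\end{proof}

\subsection{Self-dual blocks}

From now on $k=1$ and $P=q$, where $q$ is non-constant and non-composite, and $q(0)=0$. Let $Z'$ be the set of all $z\ne0$ such that
\begin{equation}\label{eq:real}
\det\big(I-z^{-1}q(X)\big)\in\R\quad\text{for all Hermitian tuples $X$ of all sizes.}
\end{equation}

\begin{lemma}\label{lem:Z}
The set $Z\setminus Z'$ is finite.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:alg}(ii), it suffices to consider $z\in Z\setminus\{0\}$ for which $q-z$ is irreducible. Let $\bB$ be a block as in the definition of $Z$, and let $m'$ be its size. For $X\in M_n(\C)^d$, put $D_n(X):=\det L_\bB(X)$. By \eqref{eq:linz}, $D_n$ divides $\det(q(X)-z)$. Taking $X=0$ shows that $B_0$ is invertible.

We claim that $D_{m'}$ is not constant. Suppose it is, and put $C_j:=B_0^{-1}B_j$. Taking $X_j=t\,\overline{C_j}$ with $t\in\C$, we see that $\sum_{j\ge1}C_j\otimes\overline{C_j}$ is nilpotent. This is the matrix of the map $W\mapsto\sum_{j\ge1}C_jWC_j^*$. Applying a high power of the map to $I$ shows that all sufficiently long products of the $C_j$ vanish. So the $C_j$ have a common null vector $v\ne0$, and $\dim\bB(\C v)=1$. By irreducibility $m'=1$, and then all $C_j$ are zero. This is impossible, as $\bB$ is non-trivial.

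Padding $X$ with zeros, we see that $D_n$ is non-constant for all $n\ge m'$. By Theorem~\ref{thm:alg}(iii), for large $n$ it is a constant multiple of $\det(q(X)-z)$. Therefore
$$
\det\big(I-z^{-1}q(X)\big)=D_n(X)/D_n(0).
$$
Let $g\bB h=\bB^*$. For Hermitian $X$,
$$
\overline{D_n(X)}=\det L_{\bB^*}(X)=\det(gh)^n\,D_n(X),
$$
so $D_n(X)/D_n(0)$ is real. This proves \eqref{eq:real} for large sizes. Smaller sizes follow by padding with zeros, because $q(0)=0$.
\end{proof}

\begin{lemma}\label{lem:line}
If $\omega q$ is pseudo-Hermitian for some $|\omega|=1$, then $Z'\subset\bar\omega\,\R$. If there is no such $\omega$, then $Z'$ is finite.
\end{lemma}
\begin{proof}
Let $q_{\rm top}$ be the homogeneous part of $q$ of highest degree. By Theorem~\ref{thm:alg}(i), for all large $n$ there is a Hermitian tuple $X^{(n)}$ of size $n$ with $\beta_n:=\det q_{\rm top}(X^{(n)})\ne0$. Let $z\in Z'$. The polynomial
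$$
t\mapsto\det\big(I-z^{-1}q(tX^{(n)})\big)
$$
is real on $\R$, so its leading coefficient $(-z)^{-n}\beta_n$ is real. Comparing two consecutive sizes, we get $z\in(\beta_{n+1}/\beta_n)\R$. Thus $Z'$ lies in a line $\bar\omega_0\R$, where $|\omega_0|=1$.

If $\omega q$ is pseudo-Hermitian, then $Z'$ contains $\bar\omega\,\R\setminus\{0\}$, so the two lines coincide. Conversely, suppose that $Z'$ is infinite. Then for every Hermitian $X$, the polynomial $w\mapsto\det(I-w\,\omega_0q(X))$ is real at infinitely many real points. Its coefficients are therefore real, and $\omega_0q$ is pseudo-Hermitian.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first treat $\mu_{q(s)}$, which has no atoms by Lemma~\ref{lem:atoms}.

In case (a), Lemmas~\ref{lem:Z} and~\ref{lem:line} show that $Z$ is finite. Proposition~\ref{prop:general}(ii) with $\mathcal F=\cE_0\cup Z$ shows that $\mu_{q(s)}$ is absolutely continuous. Its density is semialgebraic and locally bounded outside a finite set.

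In case (b), the same lemmas allow us to take for $\mathcal F$ the union of the line $\bar\omega\,\R$ and a finite set. So $\mu_{q(s)}$ has a semialgebraic density off the line, which is locally bounded outside $\mathcal F$. By Proposition~\ref{prop:general}(i) and the absence of atoms, its restriction to the line is absolutely continuous with respect to length.

Finally, $\mu=f_*\mu_{q(s)}$ by Theorem~\ref{thm:FK}. The map $f$ is proper, and it is a local diffeomorphism away from finitely many points. It sends a planar density $\rho$ to the density
$$
z\mapsto\sum_{f(w)=z}\frac{\rho(w)}{|f'(w)|^2},
$$
which is semialgebraic if $\rho$ is. It sends a measure on $\bar\omega\,\R$ which is absolutely continuous with respect to length to a measure on $\Gamma$ with the same property. Let $\cE$ consist of the critical values of $f$ and the images of the finitely many exceptional points found above. The theorem follows. \qed

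\begin{proof}[Proof of Corollary~\ref{cor:suff}]
Write $p=f(q)$ as in \eqref{eq:dec}, and suppose that $\omega q$ is pseudo-Hermitian. By Theorem~\ref{thm:main}, it is enough to reach a contradiction.

In case (i), matrices of size one give $\omega q(\R^d)\subset\R$. Then $p(\R^d)\subset f(\bar\omega\,\R)$, which has zero area.

In case (ii), use $y$, $y':=(x_1-ix_2)/\sqrt2$ and $x_3,\dots,x_d$ as free generators. The degree of $f(q)$ in any generator is $\deg f$ times that of $q$. So $q$ contains $y$ but not $y'$. As $X_1,X_2$ range over Hermitian matrices, $W:=(X_1+iX_2)/\sqrt2$ ranges over $M_n(\C)$. For fixed Hermitian $X_3,\dots,X_d$, the function
$$
W\mapsto\det\big(I-\omega q(W,X_3,\dots,X_d)\big)
$$
is holomorphic and real, hence constant. Replace $W$ with $tW$ and take the coefficient of the highest possible power of $t$. It follows that the part of $q$ of highest degree in $y$ has zero determinant for all $W$, all Hermitian $X_3,\dots,X_d$, and all $n$. This contradicts Theorem~\ref{thm:alg}(i).
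\end{proof}

\end{document}
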